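\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\bn}{\mathbf n}
\newcommand{\nr}{\mathrm{nr}}
\DeclareMathOperator{\ord}{ord}

\title[Common zeros of power sums]{Common zeros of power sums and bounded ramification: Ailon--Rudnick in codimension two}
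\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Ailon and Rudnick showed that $\gcd(f^n-1,g^n-1)$ divides a fixed polynomial when $f$ and $g$ are multiplicatively independent complex polynomials. We extend this to coprime power sums with any number of terms, provided that the ratios of their roots generate a group containing no constant other than $1$. Geometrically, on a curve in a torus which lies in no proper coset, only finitely many points have a power in a given subvariety of codimension two, identical relations being excluded. We also answer a question of Ostafe and Shparlinski, in which the two indices vary independently, for sums with multiplicatively independent roots. No dominant root is required. The proof combines an auxiliary polynomial, a count of zeros of power sums near the boundary of a $p$-adic disc, and a Frobenius argument with the bounded height theorem of Amoroso, Masser and Zannier.
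\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Ailon--Rudnick problem for power sums}

\subsubsection{Power sums}
Let $C$ be a smooth irreducible complex curve with function field $K$. A \emph{power sum}, or simple linear recurrence, is a sequence
\[
U_n=a_1\gamma_1^n+\dots+a_R\gamma_R^n\qquad(n\ge1)
\]
with coefficients $a_j\in K^\times$ and distinct roots $\gamma_j\in K^\times$. We write $\Gamma_U$ for the group generated by the ratios $\gamma_i/\gamma_j$.

\begin{definition}
A tuple $f=(f_1,\dots,f_r)$ in $K^\times$ is \emph{independent} if no non-trivial monomial in the $f_i^{\pm1}$ is constant. A finitely generated subgroup of $K^\times$ is \emph{constant-free} if it has an independent set of generators.
\end{definition}

Let $U$ and $U'$ be power sums such that $\Gamma_U\Gamma_{U'}$ is constant-free, with independent generators $f$. After dividing each sum by the $n$-th power of one of its roots, we can write them as $F(f^n)$ and $G(f^n)$, with $F,G\in K[x_1^{\pm1},\dots,x_r^{\pm1}]$. The sums are called \emph{coprime} if $F$ and $G$ are.

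\subsubsection{Subvarieties of codimension two}
Two equations in one unknown should rarely have a solution. Our first result confirms this for power sums.

\begin{theorem}\label{T1}
Let $f\colon C\to\Gm^r$ be a morphism with independent coordinates, and let $V\subset C\times\Gm^r$ be closed of codimension at least two. There are only finitely many $t\in C$ such that $(t,f(t)^n)\in V$ for some integer $n$ for which the graph of $f^n$ is not contained in $V$.
\end{theorem}

Ostafe and Shparlinski \cite[Question~2.6]{OS} ask for conditions under which two power sums have finitely many common zeros when the indices vary separately. Multiplicative independence is enough.

\begin{theorem}\label{T2}
Let $U$ and $U'$ be power sums such that $\Gamma_U\Gamma_{U'}$ is constant-free and $\Gamma_U\cap\Gamma_{U'}=\{1\}$. There are only finitely many $t\in C$ such that $U_n(t)=U'_m(t)=0$ for some $n,m\ge1$ with $U_nU'_m\neq0$.
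\end{theorem}

\begin{corollary}\label{Cgcd}
Let $U$ and $U'$ be power sums with coefficients and roots in $\C[t]$. Suppose that the roots of $U$ have no common zero and that $\Gamma_U\Gamma_{U'}$ is constant-free. If $U$ and $U'$ are coprime, then $\gcd(U_n,U'_n)$ divides a fixed non-zero polynomial whenever $U_nU'_n\ne0$. If $\Gamma_U\cap\Gamma_{U'}=\{1\}$, the same holds for $\gcd(U_n,U'_m)$ whenever $U_nU'_m\neq0$.
\end{corollary}

\begin{corollary}\label{Cmult}
Let $f$ be as in Theorem~\ref{T1} and let $F\in\C[x_1,\dots,x_r]$ be squarefree. The multiple zeros of all the non-zero functions $F(f^n)$, $n\geq1$, lie in one finite subset of $C$.
\end{corollary}

\subsubsection{Earlier work}
Ailon and Rudnick \cite{AR} deduced their theorem from the finiteness of torsion points on curves. For binary sums, Ostafe \cite{Os} and Ostafe--Shparlinski \cite{OS} used the theorems of Bombieri--Masser--Zannier \cite{BMZ} and Maurin \cite{Ma} on curves and algebraic subgroups. These arguments need the equations to be binomial.

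For general equations, the Wronskian method of Corvaja and Zannier \cite{CZ}, extended to any number of variables by Guo, Sun and Wang \cite{GSW}, bounds the number of common zeros by $\varepsilon n$. Amoroso, Masser and Zannier \cite{AMZ} proved that over $\Qb$ the zeros of a single power sum have bounded height. When the fibres of $V$ are a fixed curve, Theorem~\ref{T1} concerns a question of Levin, for which partial answers were given by Bays--Habegger \cite{BH} and Boxall \cite{Bo}; see \cite{BDK} for abelian varieties.

We do not treat groups of roots containing constants of infinite order, nor separate indices for sums whose roots are multiplicatively related. Our proofs are not effective.

\subsection{Galois orbits and strategy}
For $\bn=(n_1,\dots,n_r)$ and a Laurent polynomial $A$ with coefficients in $K$, put
\[
f^{\bn}=(f_1^{n_1},\dots,f_r^{n_r}),\qquad A_{\bn}=A(f^{\bn})\in K .
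\]
We call $\bn$ \emph{large} if all its coordinates are large and positive. The two theorems will be proved together in the following setting.

\begin{definition}
An \emph{admissible system} consists of an independent tuple $f$, non-zero coprime $F,G\in K[x_1^{\pm1},\dots,x_r^{\pm1}]$, and a set of exponents of one of two types.
\begin{itemize}
\item[(I)] The variables form one block, and $\bn=(n,\dots,n)$ with $n\ge1$.
\item[(II)] The variables form two blocks, $F$ involves only the first and $G$ only the second, and $\bn=(n,\dots,n,m,\dots,m)$ is constant on each block, with $n,m\ge1$.
\end{itemize}
A \emph{solution of exponent $\bn$} is a common zero of $F_{\bn}$ and $G_{\bn}$.
\end{definition}

Over a number field, the conjugates of a solution are solutions of the same exponent. In view of \cite{AMZ} and Northcott's theorem, the point is therefore to prove the following.

\begin{theorem}\label{T3}
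For an admissible system on a curve over $\Qb$, the number of solutions of a given large exponent is bounded independently of the exponent.
\end{theorem}

The usual route would be to bound $n$ in terms of the degree of $t$. Without a hypothesis on dominant roots, such as the one in \cite[Theorem~2.1]{OS}, this runs into the Skolem problem. We instead fix a prime $p$ and bound the degree of $t$ over $\Q_p$, with no control on $n$. There are three difficulties.
\begin{itemize}
\item The point $t$ may be highly ramified.
\item Its residue field may be large.
\item It may reduce to a zero or a pole of one of the $f_i$.
\end{itemize}

A point of ramification index $e$ has $e$ conjugates in a disc of radius $|p|^{1/e}$. Since $V$ has codimension two, there is a polynomial $A$ of degree $\delta$ such that $A_{\bn}$ vanishes to order $\gg\delta^2$ at every solution. Our main estimate, Proposition~\ref{Pzero}, says that for large $p$ the function $A_\bn$ has at most $2(\delta+1)e$ zeros in such a disc. Comparing the two counts bounds $e$.

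For the residue field, we note that successive Frobenius conjugates of a solution satisfy analytic equations in which $\bn$ is only a parameter. Such a system has boundedly many isolated solutions. A non-isolated solution satisfies a tangency condition, and Ax's theorem shows that this condition cuts down the dimension of $V$.

Near a zero of $f_i$, the terms involving $f_i^{n_i}$ can be neglected provided that $e$ is appreciably smaller than $n$. If it is not, a fixed multiple of $n$ has a sparse expansion in base $p$. This cannot happen for two primes at once.

Treating ramified and unramified points separately goes back to work on the Manin--Mumford conjecture, notably by Coleman \cite{Co} and Buium \cite{Bu}; see also \cite{DP}. The auxiliary polynomial is of the kind introduced by Stepanov \cite{St}, and is close to the Wronskians of \cite{CZ}. Proposition~\ref{Pzero} is related to the bounds of Dwork and Robba \cite{DR}, which would involve the number of terms of $A$ where we need its degree. The argument on expansions uses ideas from Derksen's work on recurrences in characteristic $p$ \cite{De} and from Senge--Straus \cite{SS}.

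\subsection{Bases of arbitrary dimension}
To pass from $\Qb$ to $\C$ we allow several parameters. Admissible systems are defined in the same way over the function field of any variety.

\begin{theorem}\label{T4}
Consider an admissible system on a normal irreducible complex variety $X$. Only finitely many prime divisors of $X$ are common zeros of $F_{\bn}$ and $G_{\bn}$ for some exponent with $F_{\bn}G_{\bn}\ne0$.
\end{theorem}

\subsection{Organisation of the text}
Section~\ref{Sprel} fixes notation. Section~\ref{Saux} constructs the auxiliary polynomial, and Section~\ref{Szero} counts its zeros in $p$-adic discs. Section~\ref{Sfrob} contains the Frobenius argument. These are combined in Section~\ref{Sram} to prove Theorem~\ref{T3}. The remaining statements are deduced in Section~\ref{Sapp}.

\section{Preliminaries}\label{Sprel}

\subsection{Curves and units}\label{Scurves}
Until Section~\ref{Sapp}, $C$ is a smooth irreducible affine curve over $\Qb$, with completion $\overline C=C\cup S$. We assume given an \'etale map $\tau\colon C\to\mathbb A^1$ and independent units $f_1,\dots,f_r$ on $C$. Put
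\[
\cL_N=H^0(\overline C,\cO(NS)),\qquad \partial=d/d\tau,\qquad \omega_i=\partial f_i/f_i .
\]
There is a constant $c_0$ with $\partial\cL_N\subset\cL_{N+c_0}$ and $\omega_i\in\cL_{c_0}$. We write $\cL_N[x]_\delta$ for the polynomials of total degree at most $\delta$ with coefficients in $\cL_N$. We keep these symbols after extending or reducing scalars. The vector field
\[
\nabla_{\bn}=\partial+\sum_i n_i\omega_i\,x_i\frac{\partial}{\partial x_i}
\]
on $C\times\Gm^r$ is tangent to the graph of $\alpha f^{\bn}$, for every constant $\alpha\in\Gm^r$. A product of two exponent vectors, such as $\bn j$, is taken coordinatewise, and a dot denotes the scalar product.

At a point $c\in C$ we use the parameter $z=\tau-\tau(c)$ and the power series
\[
g_i=f_i/f_i(c),\qquad \ell_i=\log g_i,\qquad g^\lambda=\exp(\lambda\cdot\ell).
\]
The divisors of the $f_i$ are linearly independent. So the vectors $\lambda$ for which $g^\lambda$ is a rational function form a lattice $\Lambda\subset\Q^r$, and only finitely many of them give a function of degree below a given bound.

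\subsection{Wronskians}
We include the short proof of the following standard facts.

\begin{lemma}\label{Lwr}
Fix $N$ and $R$. Let $\phi_j=b_jg^{\lambda_j}$ for $1\le j\le R$, where the $b_j\in\cL_N$ are non-zero and the $\lambda_j\in\C^r$ are distinct. The bounds below do not depend on the $b_j$ or the $\lambda_j$.
\begin{itemize}
\item[(a)] If the $\phi_j$ are linearly dependent over $\C$, then $g^{\lambda_j-\lambda_l}$ is a rational function of bounded degree for some $j\neq l$.
\item[(b)] If they are linearly independent and $\lambda_j\in\Z^r$, then $\ord_s\sum\phi_j\le\min_j\ord_s\phi_j+O(1)$ at every $s\in\overline C$.
\end{itemize}
\end{lemma}

\begin{proof}
For $i\le R$, the quotient $\partial^i\phi_j/\phi_j$ is a rational function of bounded degree. In case (a), differentiate a minimal relation. Cramer's rule expresses the ratios of its terms as quotients of minors of the matrix $(\partial^i\phi_j/\phi_j)$.

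In case (b), the Wronskian divided by $\prod\phi_j$ is a non-zero rational function of bounded degree. Replace the column of a term of least order by the sum of all columns, and compare orders at $s$.
\end{proof}

In particular, for a fixed $A\neq0$ we have $A_{\bn}\ne0$ for all large $\bn$.

\subsection{Large primes and discs}\label{Sdiscs}
Embed $\Qb$ in $\C_p$. Let $\cO_p$ be the valuation ring of $\C_p$, with $v(p)=1$. For large $p$, the curve $\overline C$ has good reduction and the points of $S$ remain distinct. We obtain a model $\cC$ of $C$ on which $\tau$ is \'etale and the $f_i$ are units. Every unit of $C$ is a constant multiple of a unit of $\cC$. The \emph{Gauss valuation} of a function is its valuation along the special fibre. That of a polynomial is the least Gauss valuation of its coefficients.

For $c\in\cC(\cO_p)$, the parameter $z$ identifies the residue disc of $c$ with $\{v(z)>0\}$. For $\theta>0$, and $\Phi=\sum c_iz^i\neq0$ convergent on this disc, put
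\[
D(c,\theta)=\{v(z)\ge\theta\},\qquad w_\theta(\Phi)=\min_i\,(v(c_i)+i\theta).
\]
Let $Z(\Phi;c,\theta)$ be the number of zeros of $\Phi$ in $D(c,\theta)$, with multiplicity. It is the left derivative of the concave function $\theta\mapsto w_\theta(\Phi)$. Hence
\begin{equation}\label{jensen}
Z(\Phi;c,\theta)\le\frac2\theta\bigl(w_\theta(\Phi)-w_{\theta/2}(\Phi)\bigr).
\end{equation}
We also use Rouch\'e's principle: if $w_\theta(\Psi-\Phi)>w_\theta(\Phi)$, then $Z(\Psi;c,\theta)=Z(\Phi;c,\theta)$.

Suppose that the data are defined over $\Q_p$. For $t\in\overline C(\Qb_p)$, let $e(t)$ be the number of its conjugates over $\Q_p^{\nr}$. If $c$ is rational over $\Q_p^{\nr}$ and has the same reduction as $t$, all these conjugates lie in $D(c,1/e(t))$.

\section{Auxiliary polynomials in codimension two}\label{Saux}

\begin{proposition}\label{Paux}
Let $W\subset C\times\Gm^r$ be a non-empty closed subvariety of dimension at most $r-1$, all of whose components dominate $C$. For every $B$ there are integers $\delta$, $N$ and $\mu>B(\delta+1)$ with the following property. For each $\bn$ there is a non-zero $A\in\cL_N[x]_\delta$ such that $A(\alpha f^{\bn})$ vanishes to order at least $\mu$ at $t$ whenever $(t,\alpha f(t)^{\bn})\in W$.
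\end{proposition}

\begin{proof}
The $i$-th derivative of $A(\alpha f^{\bn})$ is $(\nabla_{\bn}^iA)(\alpha f^{\bn})$. So it suffices that $\nabla_{\bn}^iA$ vanish on $W$ for all $i<\mu$. These polynomials lie in $\cL_M[x]_\delta$, where $M=N+c_0\mu$.

Let $\overline W$ be the closure of $W$ in $\overline C\times\mathbb P^r$. The pull-back of $S$ to $\overline W$ is a Cartier divisor of dimension at most $r-2$, and $\cO(S)$ is trivial on it. Filtering by the order of the pole along this divisor gives
\[
h^0\bigl(\overline W,\cO(MS)\otimes\cO(\delta)\bigr)\ll\delta^{r-1}+M\delta^{r-2}.
\]
Take $N=\delta^2$ and $\mu=\lfloor\varepsilon\delta^2\rfloor$, with $0<\varepsilon<1$. There are $O(\varepsilon\delta^{r+2})$ linear conditions on $\gg\delta^{r+2}$ unknowns. Choose first $\varepsilon$ small and then $\delta$ large.
\end{proof}

\section{Zeros of power sums in $p$-adic discs}\label{Szero}

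Proposition~\ref{Pzero} is the central estimate of the paper. We prepare it with two lemmas on orders of vanishing modulo $p$.

\subsection{Powers and logarithms}
Fix $\delta$ and a finite set $\cR\subset\Q$. For each partition $\{1,\dots,r\}=I\sqcup J$, consider the vectors $\rho j\in\Q^J$, where $\rho\in\cR^J$ and $j\in\{0,\dots,\delta\}^J$. Choose among them a set $X_J$ of representatives modulo $\Lambda$. For $\nu\in\mathbb A^I$, the \emph{model functions} are
\begin{equation}\label{model}
\phi=g^{\nu j+\chi}\,\ell^{\beta},\qquad j\in\mathbb N^I,\quad \chi\in X_J,\quad \beta\in\mathbb N^J,\quad |j|+|\beta|\le\delta .
\end{equation}
Their Taylor coefficients are regular functions of $(c,\nu)$. Up to any fixed order they can be reduced modulo a large prime.

\begin{lemma}\label{Ljets}
For every $N$ there are an integer $T$ and a finite set $\cR'$, with $\cR\subset\cR'\subset\Q$, such that the following holds over $\C$, and over $\Fb$ for all large $p$. If no coordinate of $\nu$ lies in $\cR'$, and the $b_\phi\in\cL_N$ are not all zero, then $\sum b_\phi\phi$ vanishes to order less than $T$ at $c$.
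\end{lemma}

\begin{proof}
We put $0$ in $\cR'$, so that the exponents $\lambda=\nu j+\chi$ are distinct. Suppose that over $\C$ there is a non-trivial identity $\sum_\lambda g^\lambda B_\lambda(\ell)=0$, where the $B_\lambda$ are polynomials with coefficients in $\cL_N$. Analytic continuation along loops in $C$ gives
\[
\sum_\lambda e^{\lambda\cdot\gamma}g^\lambda B_\lambda(\ell+\gamma)=0
\]
for all $\gamma$ in a subgroup of finite index of $(2\pi i\Z)^r$. Distinct characters of this group are linearly independent over the polynomials in $\gamma$. Collecting the terms with a given character and a given $\beta$, we obtain a non-trivial identity $\sum b_\lambda g^\lambda=0$ with $b_\lambda\in\cL_N$.

By Lemma~\ref{Lwr}(a), the difference $\nu(j-j')+\chi-\chi'$ of two distinct exponents lies in a fixed finite subset of $\Lambda$. The choice of $X_J$ forces $j\ne j'$. So some $\nu_i$ lies in a fixed finite subset of $\Q$, which we add to $\cR'$.

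The locus in $C\times(\mathbb A^1\smallsetminus\cR')^I$ where the map $(b_\phi)\mapsto\sum b_\phi\phi \bmod z^T$ is not injective is Zariski closed. These loci decrease with $T$ and have empty intersection, so one of them is empty. For this $T$ the maximal minors of the map generate the unit ideal, and this remains true modulo large primes.
\end{proof}

\begin{lemma}\label{Lcartier}
There is a constant $c_1$ such that, for large $p$, for every power $q$ of $p$ and for every $N$, each $b\in\cL_{qN}$ over $\Fb$ can be written $b=\sum_{0\le i<q}z^ib_i^{\,q}$ with $b_i\in\cL_{N+c_1}$.
\end{lemma}

\begin{proof}
Since $z$ is \'etale on $C$, there is a unique such expression with $b_i$ regular on $C$. Write $q=p^h$ and let $\mathsf C$ be the Cartier operator. Then $b_i\,dz=\mathsf C^h(z^{q-1-i}b\,dz)$. At each point of $S$ we have $\ord\mathsf C^h\eta\ge(\ord\eta+1)/q-1$ for every differential $\eta$. The claim follows, because the pole order of $z$ and the order of $dz$ are bounded.
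\end{proof}

\subsection{Statement}

\begin{proposition}\label{Pzero}
Given $\delta$ and $N$, there is an integer $T$ such that the following holds for all large $p$ and all large $\bn$. Let $c\in\cC(\cO_p)$, and let $A\in\cL_N[x]_\delta$ be non-zero, defined over $\C_p$.
\begin{itemize}
\item[(a)] For $0<\theta\le p^{-1/2}$ we have $Z(A_{\bn};c,\theta)\le 2(\delta+1)/\theta$.
\item[(b)] We have $Z(A_{\bn};c,1)\le2T$. If $A$ has Gauss valuation $0$, then
\[
w_1(A_{\bn})\le T+\delta\log\max_i n_i .
\]
\item[(c)] If $v(\alpha_i-1)\ge T+\log n_i$ for all $i$, then $Z(A(\alpha f^{\bn});c,1)=Z(A_{\bn};c,1)$.
\end{itemize}
\end{proposition}

The idea is to look at one digit of each $n_i$ in base $p$, at a position determined by $\theta$. If the digit is not exceptional, $f_i^{n_i}$ behaves like a generic power of $f_i$. If it is exceptional, a change of variable makes it behave like a logarithm.

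\subsection{Proof}

\subsubsection{The exceptional digits}
We construct finite sets $\emptyset=\cR_0\subset\dots\subset\cR_{r+1}\subset\Q$. Given $\cR_h$, form the sets $X_J$. Choose $N_h$ such that
\begin{equation}\label{slow}
a\,g^{\bn^0j}\,g^{q(\rho j_J-\chi)}\in\cL_{qN_h}
\end{equation}
whenever $q\ge1$, $a\in\cL_N$, $0\le n_i^0<q$, $j\in\mathbb N^r$, $|j|\le\delta$, $\rho\in\cR_h^J$, and $\chi\in X_J$ represents $\rho j_J$. Let $\cR_{h+1}$ be given by Lemma~\ref{Ljets}, applied to $\cR_h$ and $N_h+c_1$. Let $T$ be the largest of the integers which the lemma provides.

We take $p>\max(4,T^2)$ so large that the lemma applies at each stage, and that the elements of $\cR_{r+1}$ are $p$-integral and distinct modulo $p$.

\subsubsection{Expansion at a given level}
Let $q\ge1$ be a power of $p$. Write $n_i=n_i^0+q\nu_i$ with $0\le n_i^0<q$. There are only $r$ integers $\nu_i$, so for some $h\le r$ none of them is congruent modulo $p$ to an element of $\cR_{h+1}\smallsetminus\cR_h$. Let $J$ be the set of $i$ for which $\nu_i\equiv\rho_i\pmod p$ with $\rho_i\in\cR_h$, and let $I$ be its complement. For $i\in J$ put
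\[
\eta_i=\nu_i-\rho_i\in p\Z_p,\qquad Y_i=\frac{g_i^{q\eta_i}-1}{\eta_i},
\]
where $Y_i=q\ell_i$ if $\eta_i=0$. Then $g_i^{n_i}=g_i^{n_i^0}g_i^{q\rho_i}(1+\eta_iY_i)$. Expanding the monomials of $A$ and using \eqref{slow}, we get
\begin{equation}\label{expansion}
A_{\bn}=\sum_{j,\chi,\beta}b_{j,\chi,\beta}\;g^{q(\nu j+\chi)}\,Y^\beta,\qquad b_{j,\chi,\beta}\in\cL_{qN_h},
\end{equation}
with indices as in \eqref{model}. Suppose that the coefficients $b$ are not all zero, and scale $A$ so that their least Gauss valuation is $0$. All factors in \eqref{expansion} other than $Y^\beta$ then lie in $\cO_p[[z]]$.

\subsubsection{Upper bounds}
Put $y_i=g_i^q-1$. As $y_i\in(p,z^q)\cO_p[[z]]$, we have $w_\theta(y_i)\ge\min(1,q\theta)$. Moreover
\begin{equation}\label{Yseries}
Y_i=\sum_{k\ge1}\frac1k\binom{\eta_i-1}{k-1}y_i^k .
\end{equation}
For all $k\geq1$ we have $kp^{-2}-v(k)\ge-1$. For $k\ge p$ we have $kp^{-1/2}-v(k)\ge1$. It follows that
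\begin{equation}\label{upper}
w_\theta(A_{\bn})\ge-\delta\quad\text{if }q\theta\ge p^{-2},\qquad
w_\theta(A_{\bn})\ge0\quad\text{if }q\theta\ge p^{-1/2}.
\end{equation}

\subsubsection{A unit coefficient}
We claim that
\begin{equation}\label{lower}
\text{the coefficient of $z^k$ in $A_{\bn}$ is a unit for some $k<Tq$.}
\end{equation}
Let $\widetilde Y_i=\sum_{1\le k<p}(-1)^{k-1}y_i^k/k$ and $\theta_1=p^{-1/2}/q$. Since $p$ divides $\eta_i$, formula \eqref{Yseries} gives $w_{\theta_1}(Y_i-\widetilde Y_i)\ge1$. Let $\widetilde A\in\cO_p[[z]]$ be the result of replacing $Y$ by $\widetilde Y$ in \eqref{expansion}. Then $w_{\theta_1}(A_{\bn}-\widetilde A)\ge1$. As $Tq\theta_1<1$, the coefficients of $A_\bn-\widetilde A$ of index less than $Tq$ have positive valuation. So it is enough to prove \eqref{lower} for $\widetilde A$.

The reduction of $\widetilde Y_i$ is the $q$-th power of a series which agrees with $\ell_i$ modulo $z^T$. Hence the reduction of $\widetilde A$ is congruent modulo $z^{Tq}$ to $\sum\bar b_\phi\,\phi^q$, the sum being over the model functions. By Lemma~\ref{Lcartier} this equals
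\[
\sum_{0\le i<q}z^i\Bigl(\sum_\phi b_{\phi,i}\,\phi\Bigr)^q,\qquad b_{\phi,i}\in\cL_{N_h+c_1}.
\]
For some $i$ the $b_{\phi,i}$ are not all zero. The corresponding inner sum has order less than $T$ by Lemma~\ref{Ljets}. Different values of $i$ contribute exponents in different classes modulo $q$, so there is no cancellation. This proves \eqref{lower}.

\subsubsection{Conclusion}
Take first $q=1$. For large $\bn$ and $i\in J$, the number $\eta_i=n_i-\rho_i$ is non-zero and $v(\eta_i)\le\log n_i$. Regard the right side of \eqref{expansion} as a formal polynomial in $Y$. Substituting $Y_i=(X_i-1)/\eta_i$ recovers the coefficients of $A$, up to units of $\cC$. So the $b$ are not all zero. If $A$ has Gauss valuation $0$, their least Gauss valuation before scaling is at most $\delta\log\max n_i$. After scaling, \eqref{upper} and \eqref{lower} give $w_{1/2}(A_{\bn})\ge0$ and $w_1(A_{\bn})<T$. With \eqref{jensen}, this proves (b). It also shows that $A_{\bn}\ne0$.

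To pass to $A(\alpha f^{\bn})$, one multiplies $g_i^{\nu_i}$ by $\alpha_i$ for $i\in I$, and replaces $Y_i$ by $\alpha_iY_i+(\alpha_i-1)/\eta_i$ for $i\in J$. Under the hypothesis of (c), this changes the scaled coefficients $b$ by functions of Gauss valuation at least $T$. Hence $w_1(A(\alpha f^{\bn})-A_{\bn})\ge T$, and (c) follows from Rouch\'e's principle.

For (a), choose $q$ with $p^{-3/2}<q\theta\le p^{-1/2}$. The $b$ are not all zero, since $A_{\bn}\neq0$. After scaling, \eqref{lower} gives $w_\theta(A_{\bn})<Tq\theta<1$, and \eqref{upper} gives $w_{\theta/2}(A_{\bn})\ge-\delta$. Apply \eqref{jensen}.\qed

\section{Frobenius and points of bounded ramification}\label{Sfrob}

\subsection{Bounded families}
Fix closed affine embeddings of the varieties $C\times\Gm^l$ for $l\le r$. A subvariety has \emph{complexity at most $\Delta$} if it is the zero set of at most $\Delta$ polynomials of degree at most $\Delta$. The usual operations preserve bounded complexity \cite{DS}. This applies to irreducible components, singular loci, loci defined by rank conditions on tangent spaces, and closures of images under a fixed morphism.

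The connected stabilisers in $\Gm^r$ of the subvarieties of complexity at most $\Delta$ form a finite set. Indeed, the ideal of such a subvariety is generated by eigenvectors of bounded degree for the stabiliser. The stabiliser is then defined by the ratios of monomials occurring in the same generator.

We identify a vector $\xi$ with $r$ coordinates with the vector field $\sum\xi_ix_i\,\partial/\partial x_i$.

\subsection{A consequence of Ax's theorem}
Ax \cite{Ax} proved that if $y_1,\dots,y_h\in\C[[z]]$ are linearly independent over $\Q$ modulo constants, then $\C(y_1,\dots,y_h,e^{y_1},\dots,e^{y_h})$ has transcendence degree at least $h+1$ over $\C$.

\begin{lemma}\label{Lax}
Fix $\Delta$, and let $\bn$ be large in terms of $\Delta$. Let $V\subset C\times\Gm^r$ be an irreducible complex subvariety of complexity at most $\Delta$ and dimension at most $r-1$. Let $\xi\in\C^r$, and suppose that $T_PV\cap\langle\nabla_{\bn},\xi\rangle\ne0$ at every smooth point $P$. Then $\xi$ lies in the Lie algebra of the stabiliser of $V$.
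\end{lemma}

\begin{proof}
The conclusion means that $\xi$ is tangent to $V$. Replace $\bn$ by an arbitrary $\nu\in\C^r$. The set $\mathcal E$ of those $\nu$ for which there is a counterexample $(V,\xi)$ is constructible.

Let $\nu\in\mathcal E$. Near a general point, $V$ is tangent to a field $\nabla_\nu+u\xi$, where $u$ is a holomorphic function. So $V$ contains an analytic curve, parametrised by $z$, along which
\[
\log x_i=\nu_i\ell_i+\xi_i\psi+\text{const}
\]
for some function $\psi$. Let $h$ be the rank over $\Q$ of the $2r$ functions $\ell_i$, $\log x_i$ modulo constants. The field $\C(f,x,\ell,\psi)$ has transcendence degree at most $(r-1)+r+1$, so $h\le2r-1$. Thus $b\cdot\log x-a\cdot\ell$ is constant for some $a,b\in\Z^r$, with $b\neq0$ because $f$ is independent. This reads
\[
(b\cdot\xi)\,\psi=(a-\nu b)\cdot\ell+\text{const}.
\]

Suppose that $a\ne\nu b$. The $\ell_i$ are linearly independent over $\C$ modulo constants, so $b\cdot\xi\neq0$ and $\psi\in\C(\ell)$. Ax's theorem now gives $h\le2r-2$. So there is a second relation $(a',b')$, with $b'$ not proportional to $b$. Comparing the two expressions involving $\psi$ gives $(a-\nu b)\wedge(a'-\nu b')=0$.

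Therefore $\mathcal E$ is covered by countably many closed sets, each of one of the forms
\[
\{a=\nu b\}\ \text{ with }b\ne0,\qquad \{(a-\nu b)\wedge(a'-\nu b')=0\}\ \text{ with }b\wedge b'\neq0 .
\]
As $\mathcal E$ is constructible and $\C$ is uncountable, finitely many of them suffice. On a set of the first kind some coordinate $\nu_i$ is constant. On a set of the second kind, choose $i,j$ with $b_ib_j'\ne b_jb_i'$. The corresponding minor gives $|\nu_i\nu_j|\ll1+|\nu_i|+|\nu_j|$. So neither kind contains a large $\bn$.
\end{proof}

\subsection{Frobenius conjugates}
For the rest of this section, $p$ is a fixed large prime such that $C$, $\tau$ and $f$ are defined over $\Q_p$. Let $k=\Q_p(\pi)$, where $\pi^{(p-1)!}=p$, and let $L=k\,\Q_p^{\nr}$. The field $L$ contains every extension of $\Q_p^{\nr}$ of degree less than $p$. Let $\sigma$ be the Frobenius automorphism of $L/k$.

We use a theorem of Lipshitz \cite{Li}: \emph{for a morphism of affinoid spaces over $\C_p$, the number of isolated points in a fibre is bounded.}

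For an integer matrix $M$ with $l$ rows and $r$ columns, let $f^M\colon C\to\Gm^l$ be the corresponding tuple of monomials. Let $\nabla_M$ be the lift of $\partial$ which is tangent to the translates of its graph.

\begin{lemma}\label{Lfrob}
For every $\Delta$ there is $B$ with the following property. Let $l\le r$, and let $W\subset C\times\Gm^l$ be a reduced $k$-subvariety of complexity at most $\Delta$ and dimension at most $l-1$. Let $P=(t,f(t)^M)$ be a smooth point of $W$, where $t\in\cC(\cO_L)$ and $[k(t):k]>B$. Then $T_PW\cap\langle\nabla_M,\xi\rangle\neq0$ for some non-zero $\xi\in k^l$.
\end{lemma}

\begin{proof}
Put $y=x/f^M$. The kernel of $d\log y\colon T_PW\to L^l$ is $T_PW\cap\langle\nabla_M\rangle$, so we may assume that this map is injective. Its image $E$ is a proper subspace of $L^l$. Put $E_j=E\cap\sigma E\cap\dots\cap\sigma^jE$, so that $E_{j+1}=E\cap\sigma E_j$.

If $E_l\ne0$, then $E_j=E_{j+1}\ne0$ for some $j<l$. Hence $E_j=\sigma E_j$. By Galois descent $E_j$ contains a non-zero $\xi\in k^l$. A preimage of $\xi$ in $T_PW$ lies in $\langle\nabla_M,\xi\rangle$, as required.

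It remains to bound $[k(t):k]$ when $E_l=0$. Consider the tuples $(t_j,x_j)_{0\le j\le l}$ of integral points of $\cC\times\Gm^l$ for which all coordinates of $x_{j+1}/x_j^p$ and of $f(t_{j+1})/f(t_j)^p$ are congruent to $1$ modulo $\pi$. They form an affinoid space. Impose on it the equations
\begin{equation}\label{chain}
(t_j,x_j)\in W\quad(j\le l),\qquad \log\frac{x_{j+1}}{x_j^p}=M\log\frac{f(t_{j+1})}{f(t_j)^p}\quad(j<l).
\end{equation}
We regard the entries of $M$, and the coefficients of suitably scaled equations of $W$, as parameters in a closed unit polydisc. By Lipshitz's theorem, the number of isolated solutions of \eqref{chain} has a bound $B$ independent of $M$ and $W$.

The tuple $(P,\sigma P,\dots,\sigma^lP)$ is a solution. A tangent vector $(\zeta_j)$ to \eqref{chain} at this tuple satisfies $d\log y(\zeta_{j+1})=p\,d\log y(\zeta_j)$. So $d\log y(\zeta_0)\in E_l=0$, and all the $\zeta_j$ vanish. The solution is therefore isolated. So are its $[k(t):k]$ conjugates over $k$, whence $[k(t):k]\le B$.
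\end{proof}

\subsection{Statement}

\begin{proposition}\label{Pfrob}
For every $\Delta$ there is $B$ such that the following holds for all large $\bn$. Let $V\subset C\times\Gm^r$ be a $k$-subvariety of complexity at most $\Delta$ and dimension at most $r-1$. If $t\in\cC(\cO_L)$ and $(t,f(t)^{\bn})\in V$, then $[k(t):k]\le B$.
\end{proposition}

\begin{proof}
We argue by induction on $\dim V$, for all $\Delta$ at once, starting from the empty variety. We may assume that $V$ is reduced and irreducible over $k$. By induction we may also assume that $P=(t,f(t)^{\bn})$ is a smooth point.

Subtori of $\Gm^r$ are defined over $k$, so the geometric components of $V$ have the same connected stabiliser $H$. It belongs to a finite set. Hence $W=V/H\subset C\times\Gm^l$ has bounded complexity, and $\dim W\le l-1$. The image of $P$ is a smooth point of $W$ of the form $(t,f(t)^M)$.

If $[k(t):k]$ exceeds the bound of Lemma~\ref{Lfrob}, we lift the vector which that lemma provides. We obtain $\xi\in k^r\smallsetminus\operatorname{Lie}H$ with
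\[
T_PV\cap\langle\nabla_{\bn},\xi\rangle\ne0 .
\]
This condition defines a closed $k$-subvariety of the smooth locus of $V$. It is a proper subvariety, by Lemma~\ref{Lax} applied to a geometric component through an isomorphism $\Qb_p\simeq\C$ over $\Qb$. Its closure contains $P$, has bounded complexity, and has dimension less than $\dim V$. The induction hypothesis applies to it.
\end{proof}

\section{Ramification of common zeros}\label{Sram}

We now prove Theorem~\ref{T3}. We may remove finitely many points from the curve and multiply $F$ and $G$ by monomials. So we may assume that we are in the setting of \S\ref{Scurves}, that $F$ and $G$ are polynomials with coefficients regular on $C$, and that all components of
\[
V=\{F=G=0\}\subset C\times\Gm^r
\]
dominate $C$. Then $\dim V\le r-1$, and we may assume $V\ne\emptyset$. In type (II) we may assume by symmetry that $n\le m$.

All the data, including the points of $S$, are defined over a number field. In this section we use only large primes which split completely in that field. The threshold for $n$ to be large may depend on the prime.

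\subsection{Integral points}

\begin{proposition}\label{Pint}
For each such prime $p$, the number of solutions of exponent $\bn$ in $\cC(\cO_p)$ is bounded as $\bn$ ranges over large exponents.
\end{proposition}

\begin{proof}
Before choosing $p$, apply Proposition~\ref{Paux} to $V$, with $\mu>2(\delta+1)$. Let $t$ be a solution and $e=e(t)$. Let $c$ be an unramified point with the same reduction. The function $A_{\bn}$ vanishes to order at least $\mu$ at $e$ points of $D(c,1/e)$. If $e\ge\sqrt p$, this contradicts Proposition~\ref{Pzero}(a). Hence $e<\sqrt p$.

It follows that $t\in\cC(\cO_L)$. By Proposition~\ref{Pfrob}, $t$ lies in one of finitely many residue discs, which do not depend on $\bn$. In each of them the solutions lie in $D(c,p^{-1/2})$. By Proposition~\ref{Pzero}(a), applied to $F$, there are at most $2(\deg F+1)\sqrt p$ of them.
\end{proof}

\subsection{Initial forms at a point of $S$}
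Fix $s\in S$. Make a monomial change of variables in each block, so that at most one of the functions $f_i$ in the block is not a unit at $s$, and this one vanishes at $s$. Write $x=(x',x'')$ and $f=(f',f'')$, where $f'$ consists of the units at $s$. Choose an affine neighbourhood $C_s$ of $s$ in $\overline C$ on which the entries of $f'$ are units, with an \'etale coordinate $z$ vanishing at $s$. Sections~\ref{Saux} and~\ref{Szero} apply to $(C_s,f')$.

For large $p$, any fixed non-zero rational function is a power of $z$ times a unit of $\cO_p[[z]]$. Multiplying by it does not change the zeros, other than $s$, in the residue disc of $s$.

Let $H\neq0$ be a Laurent polynomial in the variables of one block, whose exponent we denote by $n_H$. Multiply it by a power of the $x''$-variable of the block, if there is one, and by an element of $K^\times$. We can thus arrange that $H$ is polynomial in $x''$, that its coefficients are regular on $C_s$, and that its \emph{initial form} $H^0=H|_{x''=0}$ is non-zero. For large $p$ we then have
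\begin{equation}\label{initial}
H_{\bn}\equiv H^0_{\bn}\pmod{z^{n_H}\cO_p[[z]]}.
\end{equation}
We normalise $F$ in this way. Note that $n_F=n$.

\begin{lemma}\label{Ltri}
One of the following holds.
\begin{itemize}
\item[(i)] For large $p$ and $n$, the residue disc of $s$ contains no solution.
\item[(ii)] There are linear coordinates $y$ on the $x'$-space, each depending on one block only, and elements $H_1,H_2$ of the ideal $(F,G)$, with the following properties. The polynomial $H_i$ involves only the block of $y_i$. Up to a factor in $K^\times$, its initial form is a polynomial $P_i\in K[y]$ which is monic of positive degree in $y_i$ and does not involve $y_{3-i}$.
\end{itemize}
\end{lemma}

\begin{proof}
If some $H\in(F,G)$ has a monomial as its initial form, then (i) holds by \eqref{initial}. Assume that this does not happen.

In type (II), take $H_1=F$ and $H_2=G$. Their initial forms are non-constant polynomials in disjoint sets of variables. A general linear change in each block makes them monic, up to factors in $K^\times$.

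In type (I), let $\mathfrak a$ be the intersection of $(F,G)$ with $K[x'^{\pm1},x'']$. Its zero set is the closure of the generic fibre of $V$. Hence the zero set $Y$ of $\mathfrak a+(x'')$ has codimension at least two in the $x'$-torus. It is non-empty by our assumption. After a general linear change of coordinates over $\Q$, the closure of $Y$ in affine space is finite over the space of $(y_3,y_4,\dots)$. So there are monic $P_i\in K[y_3,y_4,\dots][y_i]$ vanishing on $Y$, for $i=1,2$. Replacing them by powers, we may assume that they lie in $\mathfrak a+(x'')$. This gives $H_1$ and $H_2$.
\end{proof}

\subsection{The choice of the prime}
Call $p$ \emph{suitable for $n$} if, for every $s\in S$, the reduction of $F^0_{\bn}$ modulo $p$ vanishes at $s$ to order less than $n^{5/6}$. In that case, by \eqref{initial} and Weierstrass preparation, $F_{\bn}$ has fewer than $n^{5/6}$ zeros in the residue disc of $s$.

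\begin{lemma}\label{Ldigits}
Fix a large prime $p$. There is an integer $b\ge1$ with the following property. If $n$ is large and $p$ is not suitable for $n$, then $bn$ is a sum of a bounded number of terms $u_ip^{h_i}$, with $h_i\ge0$, non-zero integers $u_i$, and $\prod|u_i|\ll n^{1/6}$.
\end{lemma}

\begin{proof}
Constants here may depend on $p$. Choose $s$ at which the condition fails, and work in $\kappa=\Fb(\overline C)$. The reduction of $F^0_{\bn}$ is a sum of $R$ terms $\phi_j=a_j\gamma_j^n$. The $a_j$ are fixed, non-zero and regular at $s$. The $\gamma_j$ are fixed units at $s$, and their ratios are not constant.

Let $D^{(i)}$ be the Hasse derivatives with respect to $z$. By Eisenstein's theorem on algebraic power series, each $a\in\kappa^\times$ admits an effective divisor $E$ such that $D^{(i)}a/a$ has poles bounded by $iE$ for all $i$. For a given $E$, the functions with this property form a group. So one $E$ serves for all the $\phi_j$ and all $n$. Thus, for $q$ a power of $p$, the minors of the matrix
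\[
\mathcal M_q=\bigl(D^{(i)}\phi_j/\phi_j\bigr)_{i<q,\ j\le R}
\]
have degree $O(q)$. The operators $D^{(i)}$ with $i<q$ form a $\kappa$-basis of $\operatorname{End}_{\kappa^q}(\kappa)$. So the rank $\varrho(q)$ of $\mathcal M_q$ is the dimension of the span of the $\phi_j$ over the subfield $\kappa^q$. It is non-decreasing in $q$.

Suppose that $\varrho(q)=R$, and take a non-zero minor of size $R$ of $(D^{(i)}\phi_j)$. On replacing a column by the sum of all columns, we see that it vanishes at $s$ to order at least $n^{5/6}-q$. Since $\prod\phi_j$ has bounded order at $s$, we get $q\gg n^{5/6}$. Hence there is a power $q^*\asymp n^{5/6}$ of $p$ with $\varrho(q^*)<R$.

Split $1,p,\dots,q^*$ into at most $R$ consecutive intervals $[q_h,q_h']$ on which $\varrho$ is constant. For a given $h$, choose a maximal subfamily of the $\phi_j$ which is linearly independent over $\kappa^{q_h}$. It is also a basis of their span over $\kappa^{q'_h}$. So a remaining term can be written $\phi_l=\sum d_j\phi_j$, with $d_j\in\kappa^{q_h'}$. By Cramer's rule, $d_j\phi_j/\phi_l$ is a quotient of minors of $\mathcal M_{q_h}$, and so has degree $O(q_h)$. Take $j$ with $d_j\neq0$, and compute the order at a zero of $\gamma_j/\gamma_l$. Let $b$ be a common multiple of the orders of all such zeros. We find integers $\rho_h$ with
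\[
bn\equiv\rho_h\pmod{q'_h},\qquad \rho_h=O(q_h).
\]
The first $\rho_h$ is bounded. Since $q_{h+1}=pq_h'$, each difference $\rho_{h+1}-\rho_h$ is a bounded multiple of $q'_h$. Finally, $bn$ differs from the last $\rho_h$ by $uq^*$, with $u=O(n^{1/6})$.
\end{proof}

We recall a theorem of Evertse \cite[Corollary~1]{Ev}. Fix a finite set of primes, an integer $h$, and constants $c>0$ and $0\le d<1$. There are only finitely many coprime tuples of integers $(x_0,\dots,x_h)$ with sum zero, with no vanishing proper subsum, and such that the part of $|x_0\cdots x_h|$ prime to the given primes is at most $c\max|x_i|^d$.

\begin{lemma}\label{Ltwo}
Let $p\neq p'$ be large primes. For every large $n$, one of them is suitable.
\end{lemma}

\begin{proof}
Otherwise Lemma~\ref{Ldigits} gives, for a fixed $b$, an equality $bn=\sum u_ip^{h_i}=\sum u'_ip'^{\,h'_i}$. Delete the vanishing subsums on each side, and split the difference of the two sides into minimal vanishing subsums. Each of these has terms from both sides, so the gcd of its terms is $O(n^{1/3})$. Take one which contains a term $\gg n$ in absolute value, and divide it by its gcd. The resulting tuple has $\max|x_i|\gg n^{2/3}$. The part of $\prod|x_i|$ prime to $pp'$ is $O(n^{1/3})$. Evertse's theorem with $d=1/2$ bounds $n$.
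\end{proof}

\subsection{Points near $S$}

\begin{proposition}\label{Ppunct}
Fix a large prime $p$ and $s\in S$. The number of solutions of exponent $\bn$ in the residue disc of $s$ is bounded, as $\bn$ ranges over the large exponents for which $p$ is suitable for $n$.
\end{proposition}

\begin{proof}
We may assume that we are in case (ii) of Lemma~\ref{Ltri}.

\emph{Choices preceding that of $p$.} Let $\delta_0=\deg F^0$. Let $T_0$ be the constant of Proposition~\ref{Pzero} for $F^0$, using only the $x'$-variables of its block. Let $W$ be the closure, in the product of $C_s$ and the $x'$-torus, of the $K$-variety $P_1=P_2=0$. Apply Proposition~\ref{Paux} to $W$, with
\[
\mu>4T_0(\delta+1).
\]
Let $T$ be the constant of Proposition~\ref{Pzero} for these $\delta$ and $N$. As the $P_i$ are monic, their zero scheme is flat over the part of $C_s$ where their coefficients are regular. So for large $p$ the equations $P_1=P_2=0$ define $W$ above the punctured residue disc of $s$.

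Let $t$ be a solution in this disc and $e=e(t)$. Since $p$ is suitable, $e<n^{5/6}$. Suppose that $e\ge\sqrt p$. Let $t'$ be a conjugate of $t$ over $\Q_p^{\nr}$. Then $D(t',1)\subset D(s,1/e)$.

\emph{The conjugates are separated.} By \eqref{initial}, $F_{\bn}-F^0_{\bn}$ has valuation at least $n/e\ge n^{1/6}$ throughout $D(s,1/e)$. For large $n$ this exceeds $T_0+\delta_0\log n$. By Proposition~\ref{Pzero}(b) and Rouch\'e's principle, $F_{\bn}$ has at most $2T_0$ zeros in $D(t',1)$. So at least $e/(2T_0)$ of the discs $D(t',1)$ are pairwise disjoint.

\emph{Each of these discs contains $\mu$ zeros of $A_{\bn}$.} The function $(H_i)_{\bn}$ vanishes at $t'$. By \eqref{initial}, the value of $P_i$ at $(t',f'(t')^{\bn})$ has valuation at least
\[
\frac{n_{H_i}-O(1)}{e}\gg n_{H_i}^{1/6},
\]
where we used $n_{H_i}\ge n$. As $P_i$ is monic in $y_i$, we can make it vanish by changing $y_i$ by an element of valuation $\gg n_{H_i}^{1/6}$. This affects neither $P_{3-i}$ nor any other block of variables. We obtain $\alpha$ with $(t',\alpha f'(t')^{\bn})\in W$ and $v(\alpha_j-1)\gg n_j^{1/6}$ for all $j$. For large $n$ these valuations exceed $T+\log n_j$. The function $A(\alpha f'^{\,\bn})$ vanishes to order at least $\mu$ at $t'$. By Proposition~\ref{Pzero}(c), $Z(A_{\bn};t',1)\ge\mu$.

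\emph{Conclusion.} We have found $\mu e/(2T_0)>2(\delta+1)e$ zeros of $A_{\bn}$ in $D(s,1/e)$, contrary to Proposition~\ref{Pzero}(a). Hence $e<\sqrt p$, and all the solutions in the residue disc lie in $D(s,p^{-1/2})$. With centre $s$ and $\theta=p^{-1/2}$, we have for large $n$
\[
w_\theta(F^0_{\bn})\le w_1(F^0_{\bn})\le T_0+\delta_0\log n<n\theta\le w_\theta(F_{\bn}-F^0_{\bn}).
\]
So $F_{\bn}$ has as many zeros in this disc as $F^0_{\bn}$, that is, at most $2(\delta_0+1)\sqrt p$.
\end{proof}

\subsection{Proof of Theorem~\ref{T3}}
Fix two primes to which Propositions~\ref{Pint} and~\ref{Ppunct} and Lemma~\ref{Ltwo} apply. For large $\bn$, one of them, say $p$, is suitable for $n$. Every solution lies either in $\cC(\cO_p)$ or in the residue disc of a point of $S$. The two propositions bound their number.\qed

\section{Application to power sums: finiteness of common zeros}\label{Sapp}

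\subsection{Proof of Theorem~\ref{T4}}
The statement is birational. Exponents with a bounded coordinate contribute only finitely many divisors, since they leave finitely many possibilities for one of $F_{\bn}$ and $G_{\bn}$. We may therefore discard them whenever convenient.

\subsubsection{Curves over $\Qb$}
We use the following case of \cite[Theorem~1.2]{AMZ}: if $f$ is independent and $F$ is a Laurent polynomial over $\Qb(C)$, then the zeros of the non-zero functions $F(f^n)$ have bounded height. By Theorem~\ref{T3}, the solutions of large exponent also have bounded degree over a number field of definition. Northcott's theorem shows that they are finite in number.

\subsubsection{Varieties over $\Qb$}
Let $X$ be smooth and projective over $\Qb$, of dimension at least two. Choose a reduced divisor $E$ outside which the $f_i$ and the non-zero coefficients of $F$ and $G$ are units, and outside which $F$ and $G$ specialise to coprime Laurent polynomials. Let $\mathcal D$ be the set of prime divisors in the theorem which are not contained in $E$.

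Let $Y$ be a smooth irreducible curve cut out on $X$ by hyperplanes, meeting $E$ transversally at smooth points of $E$. It meets every component of $E$, so $f|_Y$ is independent. The system therefore restricts to an admissible system on $Y$. For large $\bn$, the functions $F_\bn$ and $G_\bn$ do not vanish identically on $Y$. By the case of curves, there is a finite set $\Sigma_Y\subset Y$ which contains $D\cap Y$ for all but finitely many $D\in\mathcal D$.

Near a point of $Y$, divide $F_{\bn}$ by one of its terms of least order along $E$. The quotient is regular on $X$ near this point and vanishes on $D$. Its order on $Y$ is bounded, by Lemma~\ref{Lwr}. So the local intersection numbers of $D$ and $Y$ are bounded, and the members of $\mathcal D$ have bounded degree.

Suppose that $\mathcal D$ is infinite. Its closure in the Chow variety then has an irreducible component $\mathcal Z$ of positive dimension. The points common to all members of $\mathcal Z$ form a closed set of codimension at least two. Choose $Y$ to avoid this set. A dense subset of $\mathcal Z$ consists of divisors passing through a point of $\Sigma_Y$. As $\mathcal Z$ is irreducible, one point of $\Sigma_Y$ lies on all its members. This is a contradiction.

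\subsubsection{Complex varieties}
The data descend to a field $k_1\subset\C$ which is finitely generated over $\Qb$. The field $k_1(X)$ is the function field of a variety over $\Qb$, on which the system is admissible. So only finitely many prime divisors of $X$ over $k_1$ occur. Each complex divisor in the theorem is a geometric component of one of these.\qed

\subsection{Proof of Theorems~\ref{T1} and~\ref{T2}}
In Theorem~\ref{T1}, the generic fibre of $V$ has codimension at least two. After removing finitely many points of $C$, we have $V\subset\{F=G=0\}$ for some non-zero coprime $F$ and $G$. Theorem~\ref{T4}, in type (I), deals with large positive $n$. Applied to $f^{-1}$, it deals with negative $n$ of large absolute value. Each remaining $n$ for which the graph of $f^n$ is not contained in $V$ contributes finitely many points.

Theorem~\ref{T2} is clear if one of the sums has a single term. Otherwise a basis of $\Gamma_U$ and a basis of $\Gamma_{U'}$ together form an independent tuple. Apply Theorem~\ref{T4} in type (II).\qed

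\subsection{Proof of the corollaries}
In Corollary~\ref{Cgcd}, the common zeros lie in a finite set by Theorem~\ref{T4}. At each point of $\C$ some root of $U$ does not vanish. So Lemma~\ref{Lwr} bounds the order of $U_n$ at that point, independently of $n$.

For Corollary~\ref{Cmult}, we may assume that $F$ is not a monomial. Put $\mathsf D=\sum\omega_ix_i\,\partial/\partial x_i$, so that the derivative of $F(f^n)$ is $n(\mathsf DF)(f^n)$. By Theorem~\ref{T4}, it suffices to show that $F$ and $\mathsf DF$ are coprime in $K[x^{\pm1}]$. The irreducible factors of $F$ in this ring are defined over $\C$. If such a factor $P$ divides $\mathsf DF$, then it divides $\mathsf DP$, because $F$ is squarefree. The support of $\mathsf DP$ is contained in that of $P$, so $\mathsf DP=\lambda P$ with $\lambda\in K$. Then $j\cdot\omega=\lambda$ for every exponent $j$ of $P$. As $P$ has at least two terms, this contradicts the independence of $f$.\qed

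\end{document}
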